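# Spectra of integrated covariance matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the eigenvalue distribution of the integrated covariance matrix of a $p$-dimensional Itô process from $n$ observations on a fixed interval, with $p$ comparable to $n$ or larger. Earlier solutions require the spot covariance to be a scalar multiple of a fixed matrix. We remove this restriction and allow changing correlations, volatility jumps and leverage in every asset. The estimator recovers a latent scalar path over blocks and subtracts a functional of its occupation measure from a weighted realized log-determinant. For bounded spectra it attains the Wasserstein rate $\log(2+p/n)/\log n$, which we prove is minimax even for constant volatility. We also determine how much feedback from prices to volatility is compatible with consistent estimation.

## 1. Introduction

Large panels of asset prices are commonly described by a $p$-dimensional process

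$$X_t=X_0+\int_0^t b_s\,ds+\int_0^t\sigma_s\,dW_s+J_t,\qquad t\in[0,1],\tag{1.1}$$

where $W$ is a Brownian motion and $J$ is a jump component. With $c_t=\sigma_t\sigma_t^\top$, the risk accumulated over the period is the integrated covariance matrix $\Sigma=\int_0^1c_t\,dt$. We observe $X$ at the times $i/n$ and want to estimate the spectral distribution

$$\mu=\mu_\Sigma=\frac1p\sum_{j=1}^p\delta_{\lambda_j(\Sigma)}.\tag{1.2}$$

When $p$ is of the order of $n$, the eigenvalues of the realized covariance matrix are inconsistent. For i.i.d. data the distortion can be inverted [10, 15, 17]. Zheng and Li [25] showed that these methods fail under (1.1), because the distortion depends on how $c_t$ moves in time. They solved the problem for their class $\mathcal C$, in which $\sigma_t=\gamma_tB$ with $\gamma_t$ scalar and $B$ constant. Xia and Zheng [24] added microstructure noise for that class.

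In class $\mathcal C$ all assets share one volatility path and correlations never change. Outside it, [14, 20] compute the limiting realized spectrum from given volatilities, and [16] regularizes realized eigenvalues in order to estimate the matrix. To our knowledge it has remained open whether $\mu$ itself can be recovered without this restriction.

This paper answers the question in three parts.

1. The distribution $\mu$ can be estimated consistently under arbitrary time variation, provided the number of volatility paths that $W$ can select among is, up to a small approximation error, $e^{o(np)}$.
2. For bounded spectra and $n\lesssim p\le n^2$, the minimax Wasserstein risk is of order $\log(2+p/n)/\log n$, under a polynomial version of this condition.
3. For $p\asymp n$, consistent estimation is impossible with $e^{\kappa np}$ paths, for every $\kappa>0$.

Our approach resembles the method of Li, Todorov and Tauchen [19] for volatility occupation times, continued in fixed dimension in [6, 7]. They replace the latent volatility by local estimates that are constant over blocks, and insert this path into a functional of its occupation measure. In our setting the matrix $c_t$ cannot be estimated on any block. We show that this is unnecessary. For each value of a spectral parameter, the distortion of a suitably weighted realized log-determinant is an occupation functional of a single scalar path. That path can be recovered over blocks by concave maximization, and its contribution can then be subtracted. Blocks also deal with leverage, since a volatility path frozen over blocks has too few possible values to defeat Gaussian concentration.

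Our second result can be compared with Kong and Valiant [15]. For i.i.d. data with $p\asymp n$, their bound gives the rate $\log\log n/\log n$. We obtain $1/\log n$ in the larger model (1.1), with a matching lower bound in the i.i.d. Gaussian model. We have not seen either bound before.

Several ingredients are borrowed. Our weights invert the deterministic equivalent for matrices with independent columns [23]. For constant covariance such inversions go back to Girko [12], and related corrections are used in sketching [8]. We use Lindeberg's replacement method [5], and we pass from moments to the Wasserstein distance as in [15]. The lower bound combines moment matching [13, 18] with a second moment formula for spiked models [4, 21]. We believe that the maximization formula, the treatment of leverage and the comparison of priors one eigenvector at a time are new in this problem.

Section 2 states the assumptions. Section 3 constructs the estimator and shows that it is consistent. Section 4 gives the optimal rate and the impossibility result. Section 5 treats the occupation time of the spot eigenvalues. Section 6 concludes, and the proofs are in Section 7.

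## 2. Setup and assumptions

Throughout, $W$ is an $(\mathcal F_t)$-Brownian motion of any finite dimension and $\sigma$ is predictable. All objects may depend on $n$. We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ for the operator, Frobenius and nuclear norms, and $d_1$ for the Wasserstein distance of order one. The increments are $x_i=X_{i/n}-X_{(i-1)/n}$, and $Y$ is the $p\times n$ matrix with columns $x_i$. The sampling intervals are grouped into consecutive *blocks* of $k_n$ intervals, where $1\le k_n\le n$ and the last block may be shorter.

**Assumption A.** For constants $y,\alpha\ge1$ we have $n,p\ge2$, $p\ge n/y$, $\operatorname{tr}c_t\le p$ and $\mathbb E\int_0^1|b_t|^2dt\le p$. The $p\times n$ matrix $\mathbf J$ of increments of $J$ satisfies $\mathbb E[(\operatorname{rank}\mathbf J)^2]\le r_n^2$ and $\mathbb E\|\mathbf J\|_F^2\le p^\alpha$.

The trace bound fixes the unit of measurement. Nothing else is required of $J$, so besides jumps it may contain a few pervasive factors with constant loadings. Including $r$ such factors in $\Sigma$ would change it by a matrix of rank at most $2r$, and hence change the distribution function of $\mu$ by at most $2r/p$.

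The next assumption measures the feedback from $W$ to $\sigma$.

**Assumption B.** There are a predictable process $\tilde\sigma$, a number $M_n\ge1$, and $\mathcal F_0$-measurable processes $\tau^1,\dots,\tau^{N_n}$ such that:

(i) almost surely, the path of $\tilde\sigma$ is one of $\tau^1,\dots,\tau^{N_n}$;

(ii) each $\tau=\tau^l$ satisfies $\|\tau_t\|_F^2\le p$ and $\|\tau_t\|^2\le M_n$, and $\int_{(i-1)/n}^{i/n}\tau_t\tau_t^\top dt$ is the same for all $i$ in a block;

(iii) $\mathbb E\int_0^1\|\sigma_t-\tilde\sigma_t\|_F^2\,dt\le p\,\varepsilon_n^2$.

The last condition in (ii) is void when $k_n=1$. The estimator does not use $\tilde\sigma$ or the $\tau^l$. Our bounds are expressed through

$$\delta_n=\varepsilon_n+\frac1{\sqrt n}+\frac{r_n\log p}{n}+\frac{M_nk_n}{n}+\sqrt{\frac{M_n}{np}\Big(\log N_n+\frac{n\log n}{k_n}\Big)}.\tag{2.1}$$

**Example.** (a) Suppose that $\sigma$ is independent of $W$ and $\|c_t\|\le M_n$. We may place the whole path of $\sigma$ in $\mathcal F_0$. Assumption B then holds with $k_n=N_n=1$ and $\varepsilon_n=0$. No regularity in time is needed.

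(b) Let $\sigma_t=\Psi_t(U_t)$, where $\Psi$ is $\mathcal F_0$-measurable with $\|\Psi_t(z)\|\le1$, and $U$ is any predictable process in $[0,1]^d$. Suppose that for some $C$ and $H\in(0,1]$,

$$\|\Psi_t(z)-\Psi_t(z')\|_F^2\le \frac{Cp}{d}|z-z'|^2,\qquad \mathbb E|U_t-U_s|^2\le Cd\,|t-s|^{2H}.$$

This allows rough paths, volatility jumps and arbitrary dependence on $W$. Freeze $U$ at the left endpoints of $w$ equal windows, and round each coordinate down to a multiple of $1/w$. Assumption B holds with

$$k_n=M_n=1,\qquad \varepsilon_n=O(w^{-H}),\qquad \log N_n\le dw\log(w+1).$$

If $\Psi$ does not depend on $t$, the windows can be unions of longer blocks.

Take $r_n=0$ for simplicity. Then $\delta_n\to0$ for a suitable $w$ whenever $d=o(np)$, and $\delta_n$ decays like a power of $n$ if $d\le(np)^{1-\iota}$ for some $\iota>0$. Class $\mathcal C$ corresponds to $d=1$. The model $\sigma_t=\operatorname{diag}(U_t)B_t$ has $d=p$. In it each asset has its own volatility and leverage, while the correlations follow any $\mathcal F_0$-measurable path.

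For rates of convergence we bound the spectrum.

**Assumption C.** We have $\|c_t\|\le1$ for all $t$.

## 3. The estimator and its consistency

Let $u_n=n/(2p)$. We first estimate the transform

$$\Lambda(u)=\frac1n\log\det(I+u\Sigma)=\frac pnL_\mu(u),\qquad L_\nu(u)=\int\log(1+ux)\,\nu(dx),$$

for $u\in[0,u_n]$. The relevant latent path is

$$V_t(u)=u\operatorname{tr}\Big[(I+u\Sigma)^{-1}\int_{(i-1)/n}^{i/n}c_s\,ds\Big],\qquad t\in\Big(\frac{i-1}n,\frac in\Big].\tag{3.1}$$

It takes values in $[0,1/2]$. In class $\mathcal C$ it is proportional to the local average of $\gamma_t^2$. In general its shape depends on $u$ and on the unknown $\Sigma$.

Let $\mathcal V$ be the set of paths with values in $[0,1/2]$ that are constant on blocks, and write $v_i$ for the value of $v$ on the $i$th sampling interval. With $g(v)=-\log(1-v)-v$, define

$$\Gamma(u,v)=\frac1n\log\det\Big(I+u\sum_{i=1}^n\frac{x_ix_i^\top}{1-v_i}\Big)-\int_0^1g(v_t)\,dt.\tag{3.2}$$

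Sylvester's determinant identity gives

$$n\Gamma(u,v)=\log\det\big(I_n-\operatorname{diag}(v)+uY^\top Y\big)+\sum_iv_i.\tag{3.3}$$

Hence $\Gamma$ is strictly concave in $v$. Our estimators of the path and of the transform are

$$\widehat V(u)=\operatorname*{arg\,max}_{v\in\mathcal V}\Gamma(u,v),\qquad \widehat\Lambda(u)=\max_{v\in\mathcal V}\Gamma(u,v).$$

To see why the maximum is appropriate, add $ux_ix_i^\top$ to a matrix $B\succeq I$. The log-determinant increases by $\log(1+q)$, where $q=ux_i^\top B^{-1}x_i$. Adding the mean of $ux_ix_i^\top$ would increase it by approximately $q$. The criterion converts the first quantity into the second, because

$$\max_{v\in[0,1/2]}\{\log(1-v+q)+v\}=q\qquad\text{for }q\in[0,1/2].$$

The following lemma makes this precise for deterministic volatility.

**Lemma 1.** *Let $x_i\sim N(0,C_i/n)$ be independent. Suppose that the $C_i$ are deterministic and equal within blocks, with $\operatorname{tr}C_i\le p$ and $\|C_i\|\le M$. Fix $u\in[0,u_n]$ and set*

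$$S=\frac1n\sum_iC_i,\qquad \Lambda_S=\frac1n\log\det(I+uS),\qquad v_i^*=\frac un\operatorname{tr}[C_i(I+uS)^{-1}].$$

*We have:*

*(a) for every $v\in\mathcal V$,*
$$\mathbb E\,\Gamma(u,v)\le\Lambda_S-\frac1{3n}\sum_i(v_i-v_i^*)^2+\frac M{2p};$$

*(b)* $\displaystyle\ \mathbb E\max_{v\in\mathcal V}\Gamma(u,v)\ge\Lambda_S-\frac{Mk_n}{2p}.$

Concentration of measure extends the conclusion to stochastic volatility. Unless stated otherwise, $K$ denotes a positive constant that depends only on $y$ and $\alpha$.

**Theorem 1.** *Suppose Assumptions A and B. We have:*

*(a)* $\ \mathbb E\sup_{u\le u_n}|\widehat\Lambda(u)-\Lambda(u)|\le K\delta_n$;

*(b) for each $u\le u_n$,* $\ \mathbb E\int_0^1(\widehat V_t(u)-V_t(u))^2dt\le KM_n\delta_n$.

**Remark 1.** Let $F^V(x)=\int_0^11_{\{V_t(u)\le x\}}dt$ be the occupation time of $V(u)$. If $M_n\delta_n\to0$, Theorem 1 shows that the log-determinant term in (3.2), evaluated at $\widehat V(u)$, equals $\Lambda(u)+\int g\,dF^V+o_p(1)$. The second term in (3.2) is the plug-in estimator of this bias, of the type introduced in [19].

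It remains to invert the transform. Let $\mathcal P$ be the set of probability measures on $[0,\infty)$ with mean at most one. When Assumption C is imposed, we instead take $\mathcal P$ to be the probability measures on $[0,1]$. In both cases $\mu\in\mathcal P$. Our estimator $\widehat\mu$ is a measurable minimizer of the convex criterion

$$\nu\mapsto\sup_{u\le u_n}\Big|\frac pnL_\nu(u)-\widehat\Lambda(u)\Big|,\qquad\nu\in\mathcal P.\tag{3.4}$$

With $k_n=1$ there is no tuning parameter.

**Corollary 1.** *Suppose Assumptions A and B, $p\le yn$ and $\delta_n\to0$. Then the Lévy distance between $\widehat\mu$ and $\mu$ tends to zero in probability.*

The corollary requires neither a limiting spectrum nor bounded eigenvalues.

## 4. Rate of convergence of $\widehat\mu$

### 4.1. The optimal rate

The next lemma quantifies the stability of the inversion.

**Lemma 2.** *Let $u_*\in(0,1/36]$ and $\eta\in(0,1)$. If $\nu,\nu'$ are probability measures on $[0,1]$ with $\sup_{u\le u_*}|L_\nu(u)-L_{\nu'}(u)|\le\eta$, then, with an absolute constant $K$,*

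$$d_1(\nu,\nu')\le K\,\frac{\log(1/u_*)}{\log(1/\eta)}.$$

**Theorem 2.** *Suppose Assumptions A, B and C, and $\delta_n\le1/2$. Then*

$$\mathbb E\,d_1(\widehat\mu,\mu)\le K\,\frac{\log(2+p/n)}{\log(1/\delta_n)}.$$

The rate is logarithmic although the transform is estimated at the rate $\delta_n$. This loss is unavoidable, even for i.i.d. Gaussian increments.

**Theorem 3.** *Let $n/y\le p\le n^2$. Consider the models $X=\Sigma^{1/2}W$ with deterministic $\Sigma$ satisfying $I/2\preceq\Sigma\preceq I$. For all large $n$,*

$$\inf_{\check\mu}\sup_\Sigma\ \mathbb E\,d_1(\check\mu,\mu_\Sigma)\ge \frac1K\,\frac{\log(2+p/n)}{\log n},$$

*where the infimum is over all estimators.*

These models have $\delta_n\le K\sqrt{\log n/n}$ when $k_n=1$. The two theorems therefore give the following.

**Corollary 2.** *Let $\iota\in(0,1/2)$, $k_n=1$ and $n/y\le p\le n^2$. Over all processes satisfying Assumptions A, B and C with $\delta_n\le n^{-\iota}$, the minimax risk for $\mu$ in the distance $d_1$ is of order $\log(2+p/n)/\log n$. The estimator $\widehat\mu$ attains it.*

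**Remark 2.** Order the eigenvalues increasingly. Let $\widehat Q$ be the quantile function of $\widehat\mu$, and put $\widehat\lambda_j=p\int_{(j-1)/p}^{j/p}\widehat Q$. Then $p^{-1}\sum_j|\widehat\lambda_j-\lambda_j|\le d_1(\widehat\mu,\mu)$. So Corollary 2 also gives the minimax rate for the vector of eigenvalues.

### 4.2. The case of strong feedback

Assumption B cannot be dropped, even when the volatility changes only once.

**Theorem 4.** *Let $n/y\le p\le yn$ and $\kappa>0$. There is $c_0=c_0(\kappa,y)>0$ such that, for all large $n$ and every estimator $\check\mu$, there is a process with the following properties:*

*(i) $b=J=0$ and $I/4\preceq c_t\preceq I$;*

*(ii) Assumption B holds with $k_n=M_n=1$, $\varepsilon_n=0$ and $\log N_n\le\kappa np$;*

*(iii) $\mathbb E\,d_1(\check\mu,\mu)\ge c_0$.*

Consider the processes satisfying (i) and Assumption B with $k_n=M_n=1$, $\varepsilon_n=0$ and $\log N_n\le h_n$. For $p\asymp n$, Theorems 2 and 4 show that the minimax risk over this class tends to zero **if and only if** $h_n=o(np)$.

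## 5. Estimation of the spectral occupation time

The spectrum of the average of $c_t$ differs from the average of its spectra. The latter is $\bar\mu=\int_0^1\mu_{c_t}dt$, with distribution function

$$F(x)=\frac1p\sum_{j=1}^p\int_0^11_{\{\lambda_j(c_t)\le x\}}\,dt.$$

For $p=1$ this is the occupation time of [19]. For fixed $p$, integrated spot eigenvalues are studied in [1]. We can estimate $F$ although every short window now contains far fewer observations than there are assets.

**Assumption D.** For some $C$ and $H\in(0,1]$, $\ \mathbb E\|c_t-c_s\|_1\le Cp|t-s|^H$ for all $s,t$.

Split the sampling intervals into $w=\lceil(\log n)^{1/H}\rceil$ consecutive windows whose sizes differ by at most one. On the $j$th window $[t_j,t_j+\ell_j]$, compute (3.4) with blocks of one increment from the rescaled process $\ell_j^{-1/2}(X_{t_j+\ell_js}-X_{t_j})$, $s\in[0,1]$. Call the result $\widehat\mu_j$. Let $\widehat F$ be the distribution function of $\sum_j\ell_j\widehat\mu_j$.

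**Theorem 5.** *Suppose Assumptions A–D with $k_n=1$ and $\delta_n\le n^{-\iota}$ for some $\iota>0$. For all large $n$,*

$$\mathbb E\int|\widehat F(x)-F(x)|\,dx\le K\,\frac{\log(2+p/n)+\log\log n}{\log n},$$

*where $K$ also depends on $\iota$, $C$ and $H$.*

Write $\eta^2$ for the integral on the left. Monotonicity gives $F(x-\eta)-\eta\le\widehat F(x)\le F(x+\eta)+\eta$ for all $x$, which is the analogue of the two-sided bound in [19, Lemma 2]. By Theorem 3, the rate for $p\le n^2$ is optimal up to the term $\log\log n$.

## 6. Conclusion

The spectrum of a large integrated covariance matrix can be recovered without structural restrictions on how volatilities and correlations move. The minimax rate is the same as for constant volatility, and the obstruction to consistency is feedback with entropy of order $np$. Our results concern synchronous observations without noise. We have not determined the optimal rate when $p=o(n)$ or when $\delta_n$ decays more slowly than every power of $n$, nor whether the term $\log\log n$ in Theorem 5 is needed.

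## 7. Proofs

The constant $K$ may change from one occurrence to the next. We use the inequalities

$$\log(1+s)\ge s-s^2/2\quad(s\ge0),\qquad \log(1+s)\ge s-s^2\quad(s\ge-1/2).\tag{7.1}$$

### 7.1. Proofs in Section 3

**Proof of Lemma 1.** If $0\prec G\preceq I$, then $u\le n/(2p)$ implies

$$0\le\frac un\operatorname{tr}(C_iG)\le\frac12,\qquad \frac{u^2}{n^2}\operatorname{tr}[(C_iG)^2]\le\frac{u^2}{n^2}\operatorname{tr}C_i^2\le\frac M{4p}.\tag{7.2}$$

(a) Set $a_i=1/(1-v_i+v_i^*)\in[2/3,2]$. For $0\le i\le n$ let

$$B_i=I+u\sum_{j\le i}\frac{x_jx_j^\top}{1-v_j}+\frac un\sum_{j>i}a_jC_j.$$

Fix $i\ge1$. The matrix $B=B_{i-1}-(u/n)a_iC_i$ satisfies $B\succeq I$ and is independent of $x_i$. Put $q=ux_i^\top B^{-1}x_i$ and $\bar q=\mathbb E[q\mid B]=(u/n)\operatorname{tr}(C_iB^{-1})$.

The rank-one update formula and the inequality $\log z\le a_iz-1-\log a_i$ give

$$\begin{aligned}\log\det B_i+\log(1-v_i)&=\log\det B+\log(1-v_i+q)\\&\le\log\det B+a_i(1-v_i+q)-1-\log a_i.\end{aligned}$$

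By (7.1), (7.2) and $a_i\le2$,

$$\log\det B_{i-1}\ge\log\det B+a_i\bar q-\frac M{2p}.$$

Subtract, take expectations and sum over $i$. After adding $\sum_iv_i$ to both sides we obtain

$$n\,\mathbb E\Gamma(u,v)\le\log\det B_0+\sum_i\big[a_i(1-v_i)-1-\log a_i+v_i\big]+\frac{nM}{2p}.$$

Concavity of $\log\det$ gives $\log\det B_0\le n\Lambda_S+\sum_i(a_i-1)v_i^*$. Since $a_i(1-v_i+v_i^*)=1$, it follows that

$$n\,\mathbb E\Gamma(u,v)\le n\Lambda_S-\sum_ig(v_i-v_i^*)+\frac{nM}{2p}.$$

Finally, $g(s)=\int_0^s z(1-z)^{-1}dz\ge s^2/3$ for $|s|\le1/2$.

(b) We construct a random element of $\mathcal V$ block by block. Consider block $l$, with $k$ increments, common matrix $C$ and $p\times k$ increment matrix $Y_l$. Given the values of $v$ on the earlier blocks, set

$$B=I+u\sum_{i\text{ earlier}}\frac{x_ix_i^\top}{1-v_i}+\frac un\sum_{i\text{ later}}C_i,\qquad \bar v=\frac un\operatorname{tr}(CB^{-1})\in[0,1/2],$$

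and give $v$ the value $\bar v$ on block $l$. Both $B$ and $\bar v$ depend only on earlier increments. Let $T_0=n\Lambda_S$ and

$$T_l=\log\det\Big(B+\frac{uY_lY_l^\top}{1-\bar v}\Big)-\sum_{i\text{ in blocks }1,\dots,l}g(v_i).$$

The last $T_l$ equals $n\Gamma(u,v)$.

Put $D=uY_l^\top B^{-1}Y_l-\bar vI_k\succeq-I_k/2$. By Sylvester's identity,

$$\log\det\Big(B+\frac{uY_lY_l^\top}{1-\bar v}\Big)-kg(\bar v)=\log\det B+\log\det(I_k+D)+k\bar v.$$

The determinant in $T_{l-1}$ is that of $B+(uk/n)C$, and its logarithm is at most $\log\det B+k\bar v$. Hence, by (7.1),

$$T_l-T_{l-1}\ge\log\det(I_k+D)\ge\operatorname{tr}D-\|D\|_F^2.$$

Conditionally on the earlier increments, $D$ has mean zero. Its off-diagonal entries have variance $(u/n)^2\operatorname{tr}[(CB^{-1})^2]$, and its diagonal entries have twice this variance. By (7.2),

$$\mathbb E(T_l-T_{l-1})\ge-\frac{k(k+1)M}{4p}\ge-k\,\frac{Mk_n}{2p}.$$

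Summing over the blocks proves (b). ∎

The proof of Theorem 1 needs three deterministic bounds. We write $\Gamma_Y$ to show the dependence of (3.2) on the data.

**Lemma 3.** *Let $p\ge n/y$, $u\in[0,u_n]$ and $v,v'\in\mathcal V$. For all $p\times n$ matrices $Y,Y'$:*

*(a)* $|\Gamma_Y(u,v)-\Gamma_Y(u,v')|\le\max_i|v_i-v_i'|$;

*(b)* $|\Gamma_Y(u,v)-\Gamma_{Y'}(u,v)|\le2p^{-1/2}\|Y-Y'\|_F$;

*(c)* $|\Gamma_Y(u,v)-\Gamma_{Y'}(u,v)|\le n^{-1}\operatorname{rank}(Y-Y')\log(1+y\|Y\|^2+y\|Y'\|^2)$.

**Proof.** Let $R=(I_n-\operatorname{diag}(v)+uY^\top Y)^{-1}$, so that $0\prec R\preceq2I$. By (3.3), the derivative of $n\Gamma$ in $v_i$ is $1-R_{ii}\in[-1,1]$. This gives (a).

The gradient of $n\Gamma$ in $Y$ is $2uYR$. Since $uY^\top Y\preceq R^{-1}$, its squared Frobenius norm is at most $4u\operatorname{tr}R\le8un\le4n^2/p$. This gives (b).

For (c), let $s_1\ge s_2\ge\cdots$ be the singular values of $\sqrt u\,Y(I-\operatorname{diag}(v))^{-1/2}$, and define $s_j'$ likewise from $Y'$. With $r=\operatorname{rank}(Y-Y')$, Weyl's inequality gives $s_{j+r}\le s_j'$. Therefore

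$$\sum_j\log(1+s_j^2)\le\sum_j\log(1+s_j'^2)+r\log(1+s_1^2).$$

Moreover $s_1^2\le2u\|Y\|^2\le y\|Y\|^2$. Exchanging $Y$ and $Y'$ completes the proof. ∎

**Proof of Theorem 1.** Quantities with a tilde are computed from $\tilde\sigma$ and the process $\int\tilde\sigma\,dW$.

*Step 1.* We replace $\sigma$ by $\tilde\sigma$. Let $Y'=Y-\mathbf J$. The Itô isometry and the Cauchy–Schwarz inequality give

$$\mathbb E\|Y'-\tilde Y\|_F^2\le2p\varepsilon_n^2+2p/n,\qquad \mathbb E\|Y'\|_F^2\le4p.$$

Apply Lemma 3(b) to $(Y',\tilde Y)$ and Lemma 3(c) to $(Y,Y')$. For the second term, use the Cauchy–Schwarz inequality and the concavity of $z\mapsto\log^2(e+z)$. This yields

$$\mathbb E\sup_{u,v}|\Gamma(u,v)-\tilde\Gamma(u,v)|\le K\Big(\varepsilon_n+\frac1{\sqrt n}+\frac{r_n\log p}n\Big).\tag{7.3}$$

Next, $\|c_t-\tilde c_t\|_1\le2\sqrt p\,\|\sigma_t-\tilde\sigma_t\|_F$, so

$$\mathbb E\int_0^1\|c_t-\tilde c_t\|_1dt\le2p\varepsilon_n.\tag{7.4}$$

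Differentiation along the segment from $\Sigma$ to $\tilde\Sigma$ shows that $|\Lambda(u)-\tilde\Lambda(u)|\le(u/n)\|\Sigma-\tilde\Sigma\|_1$. Hence

$$\mathbb E\sup_u|\Lambda(u)-\tilde\Lambda(u)|\le\varepsilon_n.\tag{7.5}$$

*Step 2.* We treat all the paths $\tau^l$ simultaneously. Let $\mathcal U$ consist of the points $ju_n/n$, $0\le j\le n$, and the value of $u$ in part (b). Let $\mathcal V_0\subset\mathcal V$ consist of the paths whose values are multiples of $1/(2n)$. Write $\Gamma^l$ for the criterion computed from $\int\tau^l\,dW$.

Conditionally on $\mathcal F_0$, the increments of $\int\tau^l\,dW$ satisfy the hypotheses of Lemma 1 with $M=M_n$. They have the law of $(C_i/n)^{1/2}z_i$, with independent standard Gaussian vectors $z_i$. By Lemma 3(b), both $\Gamma^l(u,v)$ and $\max_{v\in\mathcal V}\Gamma^l(u,v)$ are Lipschitz functions of $(z_i)$, with constant $\rho=2\sqrt{M_n/(np)}$.

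A centered $\rho$-Lipschitz function $\xi$ of a standard Gaussian vector satisfies $\mathbb Ee^{s\xi}\le e^{s^2\rho^2/2}$ [3, Theorem 5.5]. So the largest absolute value of $m$ such variables has mean at most $\rho\sqrt{2\log(2m)}$, whatever their dependence.

Let $Z$ be the largest absolute deviation from the $\mathcal F_0$-conditional mean among all these variables, with $l\le N_n$, $u\in\mathcal U$ and $v\in\mathcal V_0$. There are at most $2N_n(n+2)(n+1)^{\lceil n/k_n\rceil}$ of them. Therefore

$$\mathbb EZ\le K\sqrt{\frac{M_n}{np}\Big(\log N_n+\frac{n\log n}{k_n}\Big)}.\tag{7.6}$$

Two stochastic integrals agree almost surely on the event where their integrands have the same path [22, Chapter IV]. Thus $\tilde\Gamma=\Gamma^l$ on $\{\tilde\sigma=\tau^l\}$, and these events cover the sample space.

Now apply Lemma 1, and pass from $\mathcal V_0$ to $\mathcal V$ with Lemma 3(a). Almost surely, for all $u\in\mathcal U$ and $v\in\mathcal V$,

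$$\begin{aligned}\tilde\Gamma(u,v)&\le\tilde\Lambda(u)-\frac13\int_0^1(v_t-\tilde V_t(u))^2dt+Z+\frac{M_n}{2p}+\frac1n,\\ \max_{v\in\mathcal V}\tilde\Gamma(u,v)&\ge\tilde\Lambda(u)-Z-\frac{M_nk_n}{2p}.\end{aligned}$$

*Step 3.* Set

$$\Xi=\sup_{u,v}|\Gamma-\tilde\Gamma|+\sup_u|\Lambda-\tilde\Lambda|+Z+\frac{M_nk_n}{2p}+\frac1n.$$

By (7.3), (7.5) and (7.6), $\mathbb E\Xi\le K\delta_n$. For $u\in\mathcal U$, Step 2 gives

$$\Lambda(u)-\Xi\le\widehat\Lambda(u)\le\Lambda(u)-\frac13\int_0^1(\widehat V_t(u)-\tilde V_t(u))^2dt+\Xi.\tag{7.7}$$

Both $\Lambda$ and $\widehat\Lambda$ are nondecreasing. Since $\Lambda'\le p/n$, the function $\Lambda$ increases by at most $1/(2n)$ between neighboring points of $\mathcal U$. Hence $\sup_u|\widehat\Lambda-\Lambda|\le\Xi+1/(2n)$, which proves (a).

For (b), the resolvent identity gives

$$\|(I+u\Sigma)^{-1}-(I+u\tilde\Sigma)^{-1}\|_1\le u\|\Sigma-\tilde\Sigma\|_1.$$

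Together with $\|\tilde c_t\|\le M_n$, this implies

$$\int_0^1|V_t(u)-\tilde V_t(u)|\,dt\le\frac un(1+uM_n)\int_0^1\|c_t-\tilde c_t\|_1dt.$$

By (7.4), the right side has mean at most $KM_n\varepsilon_n$. Both paths lie in $[0,1/2]$, so the same bound holds for their squared distance. Part (b) now follows from (7.7). ∎

**Proof of Corollary 1.** Since $\mu\in\mathcal P$, the definition (3.4) and Theorem 1(a) give

$$\mathbb E\sup_{u\le u_n}|L_{\widehat\mu}(u)-L_\mu(u)|\le K\delta_n.\tag{7.8}$$

Here $u_n\ge u_*=1/(2y)$.

The set $\mathcal P$ is weakly compact. The map $\nu\mapsto L_\nu\in C[0,u_*]$ is continuous on it, because $\log(1+ux)$ is uniformly integrable over $\mathcal P$ and every $L_\nu$ is 1-Lipschitz.

The map is also injective. Indeed, $L_\nu$ is analytic on $(0,\infty)$, and $1-uL_\nu'(u)=\int(1+ux)^{-1}\nu(dx)$ determines the Stieltjes transform of $\nu$. A continuous injection on a compact metric space has a uniformly continuous inverse, so (7.8) proves the claim. ∎

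### 7.2. Proofs in Section 4.1

**Proof of Lemma 2.** We use two classical facts [9, Chapters 4 and 7].

First, a polynomial of degree $\ell$ bounded by one on $[0,1]$ is bounded by $(3+\sqrt8)^\ell\le6^\ell$ on the complex unit disc, by Bernstein's inequality. Its coefficients are then at most $6^\ell$ in absolute value, by Cauchy's estimate.

Second, by Jackson's theorem, a 1-Lipschitz function on $[0,1]$ is within $K/m$ of a polynomial of degree $m$.

Let $\Delta_j=\int x^jd(\nu-\nu')\in[-1,1]$. Choose the integer $\ell\ge0$ with $u_*^{\ell+1}\le\eta<u_*^\ell$. Then $\ell+1\ge\log(1/\eta)/\log(1/u_*)$. Since $d_1\le1$, we may assume $\ell\ge6$.

Expanding the logarithm shows that the polynomial $\sum_{j=1}^\ell(-1)^{j+1}\Delta_ju_*^jz^j/j$ is bounded on $[0,1]$ by $\eta+2u_*^{\ell+1}\le3\eta$. As $6^\ell\le u_*^{-\ell/2}\le\eta^{-1/2}$, we get

$$|\Delta_j|\le3j\,u_*^{-j}\eta^{1/2},\qquad j\le\ell.$$

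Take $m=\lfloor\ell/6\rfloor$. A 1-Lipschitz function vanishing at zero is within $K/m$ of a polynomial of degree $m$ whose coefficients are at most $K6^m\le Ku_*^{-m/2}$. By Kantorovich duality,

$$d_1(\nu,\nu')\le\frac Km+Km^2u_*^{-3m/2}\eta^{1/2}\le\frac Km+K\ell^2\eta^{1/4}\le\frac K{\ell+1}.$$

The last step uses $\eta<36^{-\ell}$. ∎

**Proof of Theorem 2.** The bound (7.8) does not require $p\le yn$. By Markov's inequality, the supremum in (7.8) exceeds $\delta_n^{1/2}$ with probability at most $K\delta_n^{1/2}$. On this event we use $d_1\le1$. Off it, we apply Lemma 2 with $\eta=\delta_n^{1/2}$ and $u_*=\min(u_n,1/36)$. It remains to note that $\log(1/u_*)\le K\log(2+p/n)$ and $\delta_n^{1/2}\le K/\log(1/\delta_n)$. ∎

**Proof of Theorem 3.** *Step 1.* We construct two priors. Set

$$a=(8y)^{-1/2},\qquad m=4\Big\lceil\frac{2\log p}{\log(2+p/n)}\Big\rceil,\qquad r=\lfloor p/2\rfloor.$$

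Since $p\le n^2$, we have $m\le K\log n/\log(2+p/n)$, and $2m\le n$ for large $n$.

Let $\nu_0$ and $\nu_1$ be the laws of $\theta=a(1+\cos\phi)/2$, where $\phi$ is uniform on the even, respectively odd, multiples of $\pi/m$ in $[0,2\pi)$. In both cases $\mathbb E\cos(j\phi)=0$ for $1\le j<m$. So $\nu_0$ and $\nu_1$ have the same moments of order less than $m$.

Under prior $h\in\{0,1\}$, let

$$\Sigma=\frac12\Big(I+\sum_{j=1}^r\theta_je_je_j^\top\Big),$$

where the $\theta_j$ are i.i.d. with law $\nu_h$, and $(e_1,\dots,e_r)$ is an independent, uniformly distributed orthonormal frame. Let $\mathbb P_h$ be the resulting law of the data.

*Step 2.* We show that $\mathrm{TV}(\mathbb P_0,\mathbb P_1)\le1/p$. Change the law of $\theta_j$ from $\nu_0$ to $\nu_1$ for one index $j$ at a time. To bound the effect of one change, condition on $(\theta_l,e_l)_{l\ne j}$.

Then $e_j$ is uniform on the unit sphere of the orthogonal complement of the other vectors, which has dimension $p_0=p-r+1\ge p/2$. The components of the data along the other vectors are independent of $(\theta_j,e_j)$ and of the remaining components. It therefore suffices to compare two mixtures of $N(0,I_{p_0}+\theta ee^\top)^{\otimes n}$, with $e$ uniform and $\theta\sim\nu_0$ or $\theta\sim\nu_1$. Let $f_0,f_1$ be their densities with respect to $Q=N(0,I_{p_0})^{\otimes n}$.

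A Gaussian integration shows that the densities with parameters $(\theta,e)$ and $(\theta',e')$ have $L^2(Q)$ inner product

$$\det\big(I-\theta\theta'\,ee^\top e'e'^\top\big)^{-n/2}=\big(1-\theta\theta'\langle e,e'\rangle^2\big)^{-n/2}.$$

Expand this in powers of $\theta\theta'$ and use $\mathbb E\langle e,e'\rangle^{2j}=\prod_{i=0}^{j-1}(1+2i)/(p_0+2i)$. We obtain

$$\|f_0-f_1\|_{L^2(Q)}^2=\sum_{j\ge m}\beta_j\Big(\int\theta^jd(\nu_0-\nu_1)\Big)^2\le\sum_{j\ge m}\beta_ja^{2j},$$

where

$$\beta_j=\prod_{i=0}^{j-1}\frac{1+2i}{2+2i}\cdot\frac{n+2i}{p_0+2i}\le\prod_{i=0}^{j-1}\frac{n+2i}{p_0+2i}.$$

Put $\omega=\min(1,4n/p)$. If $n\le p_0$, every factor in the last product is at most one, and the first $m$ factors are at most $\omega$. If $n>p_0$, then $\omega=1$ and every factor is at most $2y$. In both cases $\beta_ja^{2j}\le\omega^m4^{-j}$ for $j\ge m$. Hence

$$\|f_0-f_1\|_{L^2(Q)}^2\le\tfrac43(\omega/4)^m.$$

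Since $\omega/4\le(2+p/n)^{-1/2}$, summing over the $r$ changes gives

$$\mathrm{TV}(\mathbb P_0,\mathbb P_1)\le p\,(2+p/n)^{-m/4}\le1/p.$$

*Step 3.* We separate the spectra. Let $E=\{(1+\theta)/2:\theta\in\operatorname{supp}\nu_0\}$, and define

$$T(\nu)=\int\min\{\operatorname{dist}(x,E),a/m\}\,\nu(dx).$$

Then $0\le T\le a/m$, and $T$ is 1-Lipschitz for $d_1$. As $m$ is even, $1/2\in E$. So $T(\mu_\Sigma)=0$ under prior 0.

Under $\nu_1$, the angle $\phi$, reflected into $[0,\pi]$, lies in $[\pi/4,3\pi/4]$ with probability at least $1/2$. In that case every even multiple $\phi'\in[0,\pi]$ of $\pi/m$ satisfies

$$|\cos\phi-\cos\phi'|\ge2\sin(\pi/8)\sin\big(\pi/(2m)\big)\ge\frac3{4m}.$$

The corresponding eigenvalue is then at distance at least $3a/(16m)$ from $E$. Since $r/p\ge1/3$, we get $\mathbb E_1T(\mu_\Sigma)\ge a/(32m)$. For any estimator $\check\mu$,

$$\frac a{32m}\le\mathbb E_1d_1(\check\mu,\mu_\Sigma)+\mathbb E_1T(\check\mu)\le\mathbb E_1d_1(\check\mu,\mu_\Sigma)+\mathbb E_0d_1(\check\mu,\mu_\Sigma)+\frac a{mp}.$$

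For $p\ge64$, one of the two Bayes risks is therefore at least $a/(128m)$. ∎

### 7.3. Proofs in Section 4.2

**Proof of Theorem 4.** *Step 1.* Consider the symmetric matrices with zero diagonal and off-diagonal entries $\pm1/(3\sqrt p)$. They are indexed by $P=p(p-1)/2$ signs, and all have squared Frobenius norm $(p-1)/9$.

The norm of a random symmetric sign matrix is $(2+o_p(1))\sqrt p$ [11]. So for large $p$ at least half of our matrices have norm at most one. By Hoeffding's inequality, a Hamming ball of radius $P/4$ contains a fraction at most $e^{-P/8}$ of all sign vectors. Greedy selection thus gives at least $e^{P/8}/2$ matrices of norm at most one, with pairwise squared Frobenius distances at least $(p-1)/9$.

Let $\kappa'=\min\{\kappa/(2y),1/20\}$, and keep a subset $\mathcal A$ of $\lceil e^{\kappa'p^2}\rceil$ of these matrices. For large $n$, $\log|\mathcal A|\le\kappa np$. Put $a=\min\{1/2,\sqrt{\kappa'/y}\}$ and $c(A)=(I+aA)/2$.

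*Step 2.* Let $A$ be uniform on $\mathcal A$ and $\mathcal F_0$-measurable. Set $t_1=\lfloor n/2\rfloor/n$. In both of the following models, $\sigma_t=c_t^{1/2}$ and $c_t=c(A)$ for $t\le t_1$.

- In model 0, $c_t=c(A)$ also for $t>t_1$.
- In model 1, $c_t=c(A')$ for $t>t_1$. Here $A'$ is drawn from the conditional law of $A$ given the observations up to $t_1$, using an independent $\mathcal F_0$-measurable uniform variable.

Both models satisfy (i) and (ii), since given $\mathcal F_0$ there are at most $|\mathcal A|$ possible paths.

The observations up to $t_1$ have the same joint law with $A'$ as with $A$. Given this pair, the later increments are independent centered Gaussian vectors with covariance $c(A')/n$, respectively $c(A)/n$. Hence the observations have exactly the same law in the two models.

*Step 3.* The mutual information between $A$ and the observations up to $t_1$ is at most the largest Kullback–Leibler divergence of their conditional law from their law under $c=I/2$. By (7.1), this is at most

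$$\frac n4a^2\|A\|_F^2\le\frac{\kappa'p^2}{36}.$$

Fano's inequality gives $\mathbb P(A'\ne A)\ge1/2$ for large $n$.

Let $T(\nu)=\int\min(x^2,1)\,\nu(dx)$, which is 2-Lipschitz for $d_1$. In model 0, $T(\mu)$ equals the constant $T_0=\frac14\{1+a^2(p-1)/(9p)\}$. In model 1, $\Sigma=c(t_1A+(1-t_1)A')$, and so

$$T_0-T(\mu)=\frac{a^2t_1(1-t_1)}{4p}\|A-A'\|_F^2.$$

The mean of this difference is at least $a^2/K$. Because the observations have the same law in both models,

$$\frac{a^2}K\le\mathbb E_0|T_0-T(\check\mu)|+\mathbb E_1|T(\check\mu)-T(\mu)|\le2\,\mathbb E_0d_1(\check\mu,\mu)+2\,\mathbb E_1d_1(\check\mu,\mu).$$

So (iii) holds in one of the two models. ∎

### 7.4. Proofs in Section 5

**Proof of Theorem 5.** For large $n$, each window contains between $n/(2w)$ and $2n/w$ increments. The rescaled process on window $j$ has integrated covariance $\bar c_j=\ell_j^{-1}\int_{t_j}^{t_j+\ell_j}c_t\,dt$.

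It satisfies Assumptions A, B and C with the same $y$, $r_n$, $M_n$ and $N_n$, with $\alpha+1$ in place of $\alpha$, and with $\sqrt{2w}\,\varepsilon_n$ in place of $\varepsilon_n$. Its quantity (2.1) is therefore at most $Kw\delta_n\le n^{-\iota/2}$. By Theorem 2,

$$\mathbb E\,d_1(\widehat\mu_j,\mu_{\bar c_j})\le K\,\frac{\log(2+2wp/n)}{\log n}.$$

Lidskii's inequality [2, Chapter III] gives $d_1(\mu_S,\mu_{S'})\le p^{-1}\|S-S'\|_1$ for symmetric matrices $S,S'$. By Assumption D, for $t$ in window $j$,

$$\mathbb E\,d_1(\mu_{\bar c_j},\mu_{c_t})\le Kw^{-H}\le\frac K{\log n}.$$

Finally, $\int|\widehat F-F|\,dx=d_1(\sum_j\ell_j\widehat\mu_j,\bar\mu)$. By convexity of $d_1$, this is at most $\sum_j\int_{t_j}^{t_j+\ell_j}d_1(\widehat\mu_j,\mu_{c_t})\,dt$. The two bounds above and $\log w\le K\log\log n$ complete the proof. ∎

## References

[1] Aït-Sahalia, Y. and Xiu, D. (2019). Principal component analysis of high-frequency data. *J. Amer. Statist. Assoc.* **114** 287–303.

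[2] Bhatia, R. (1997). *Matrix Analysis*. Springer.

[3] Boucheron, S., Lugosi, G. and Massart, P. (2013). *Concentration Inequalities*. Oxford Univ. Press.

[4] Cai, T. T., Ma, Z. and Wu, Y. (2015). Optimal estimation and rank detection for sparse spiked covariance matrices. *Probab. Theory Related Fields* **161** 781–815.

[5] Chatterjee, S. (2006). A generalization of the Lindeberg principle. *Ann. Probab.* **34** 2061–2076.

[6] Chen, D., Li, J., Xie, T. and Yan, C. (2026). Glivenko–Cantelli theorems for integrated volatility functionals in pure-jump semimartingales with an application to cryptocurrency markets. arXiv:2609.07301.

[7] Christensen, K., Thyrsgaard, M. and Veliyev, B. (2019). The realized empirical distribution function of stochastic variance with application to goodness-of-fit testing. *J. Econometrics* **212** 556–583.

[8] Dereziński, M., Liao, Z., Dobriban, E. and Mahoney, M. W. (2021). Sparse sketches with small inversion bias. In *Proc. Conference on Learning Theory*.

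[9] DeVore, R. A. and Lorentz, G. G. (1993). *Constructive Approximation*. Springer.

[10] El Karoui, N. (2008). Spectrum estimation for large dimensional covariance matrices using random matrix theory. *Ann. Statist.* **36** 2757–2790.

[11] Füredi, Z. and Komlós, J. (1981). The eigenvalues of random symmetric matrices. *Combinatorica* **1** 233–241.

[12] Girko, V. L. (1995). *Statistical Analysis of Observations of Increasing Dimension*. Kluwer.

[13] Han, Y., Jiao, J., Weissman, T. and Wu, Y. (2020). Optimal rates of entropy estimation over Lipschitz balls. *Ann. Statist.* **48** 3228–3250.

[14] Heinrich, C. and Podolskij, M. (2014). On spectral distribution of high dimensional covariation matrices. Preprint.

[15] Kong, W. and Valiant, G. (2017). Spectrum estimation from samples. *Ann. Statist.* **45** 2218–2247.

[16] Lam, C. and Feng, P. (2018). A nonparametric eigenvalue-regularized integrated covariance matrix estimator for asset return data. *J. Econometrics* **206** 226–257.

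[17] Ledoit, O. and Wolf, M. (2015). Spectrum estimation: A unified framework for covariance matrix estimation and PCA in large dimensions. *J. Multivariate Anal.* **139** 360–384.

[18] Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* **113** 221–253.

[19] Li, J., Todorov, V. and Tauchen, G. (2013). Volatility occupation times. *Ann. Statist.* **41** 1865–1891.

[20] Mei, T., Wang, C. and Yao, J. (2023). On singular values of data matrices with general independent columns. *Ann. Statist.* **51** 624–645.

[21] Onatski, A., Moreira, M. J. and Hallin, M. (2013). Asymptotic power of sphericity tests for high-dimensional data. *Ann. Statist.* **41** 1204–1231.

[22] Protter, P. (2005). *Stochastic Integration and Differential Equations*, 2nd ed. Springer.

[23] Wagner, S., Couillet, R., Debbah, M. and Slock, D. T. M. (2012). Large system analysis of linear precoding in correlated MISO broadcast channels under limited feedback. *IEEE Trans. Inform. Theory* **58** 4509–4537.

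[24] Xia, N. and Zheng, X. (2018). On the inference about the spectral distribution of high-dimensional covariance matrix based on high-frequency noisy observations. *Ann. Statist.* **46** 500–525.

[25] Zheng, X. and Li, Y. (2011). On the estimation of integrated covariance matrices of high dimensional diffusion processes. *Ann. Statist.* **39** 3121–3151.
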